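# Optimal regularity of $p$-harmonic and $\infty$-harmonic potentials in convex rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peng, Zhang and Zhou proved that the $\infty$-harmonic potential of a convex ring in $\mathbb R^n$ is $C^1$ and is the $C^1$ limit of the $p$-harmonic potentials. We prove that, in every dimension, these potentials are locally semiconcave, are locally $C^{1,1/3}$, and have Hessian locally in weak $L^{3/2}$. The constants depend only on $n$, and not on the ring or on $p\in[3,\infty]$. The exponents $1/3$ and $3/2$ are optimal in every dimension.

## 1. Introduction

Let $n\ge2$, let $\Omega_0\subset\mathbb R^n$ be a bounded convex domain, and let $K\subset\Omega_0$ be nonempty, compact and convex. The potential $u_p\in C(\overline\Omega)$ of the convex ring $\Omega=\Omega_0\setminus K$ solves
$$\Delta_pu_p=0\ \text{ in }\Omega,\qquad u_p=0\ \text{ on }\partial\Omega_0,\qquad u_p=1\ \text{ on }\partial K .$$
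For $p=\infty$ the equation is $\Delta_\infty u=\langle D^2u\,Du,Du\rangle=0$ in the viscosity sense. Throughout, $3\le p\le\infty$. If $K$ has empty interior we also assume $p>n$, so that $u_p$ exists.

### Previous results

The main theorem of Peng, Zhang and Zhou [PZZ] states that $u_\infty\in C^1(\Omega)$, that $Du_\infty\ne0$, and that $u_p\to u_\infty$ in $C^1_{\rm loc}$. They also show that $|Du_\infty|\in W^{1,2}_{\rm loc}$ and that $D^2u_\infty$ is a Radon measure. For $n=2$ they prove twice differentiability almost everywhere. Also for $n=2$, Lindgren and Lindqvist [LL] proved uniqueness of ascending streamlines.

Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ [A] suggests that the optimal regularity of $\infty$-harmonic functions is $C^{1,1/3}$ and $W^{2,s}$ for $s<3/2$. The best results known to us are the following.

* For $n\ge3$, a recent preprint of OpenAI [O] gives interior $C^{1,\alpha_n}$ estimates for all $\infty$-harmonic functions. The exponent $\alpha_n>0$ is not explicit.
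* For $n=2$, after work of Savin [S] and Evans–Savin [ES], Xu [X] proved that all $\infty$-harmonic functions are $C^{1,1/3}_{\rm loc}$, and that the $p$-harmonic approximations converge in $C^1_{\rm loc}$. Sobral, Teixeira and Urbano [STU] deduced interior estimates for $p=\infty$ with every exponent below $1/3$. Xu [X, §1.1] asks whether an endpoint estimate holds, and whether it is uniform in $p$.
* Brustad [B] showed that the potential of the punctured square is exactly $C^{1,1/3}$.
* For $n=2$, Koch, Zhang and Zhou [KZZ] proved $|Du|\in W^{1,2}_{\rm loc}$ for all $\infty$-harmonic functions.

### New results

**Theorem 1.** *There is a constant $C$, depending only on $n$, with the following property. Let $\Omega$ and $p\in[3,\infty]$ be as above, let $B_{4r}\subset\Omega$ be a ball, and put $\omega=\operatorname{osc}_{B_{4r}}u_p\le1$. Then, on the concentric balls:*

*(a) $D^2u_p\le C\omega r^{-2}I$ in $B_{2r}$ in the sense of distributions.*

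*(b) $|Du_p(x)-Du_p(y)|\le C\omega r^{-4/3}|x-y|^{1/3}$ for all $x,y\in B_r$.*

*(c) $u_p\in W^{2,1}(B_r)$, and for every $t>0$,*
$$\big|B_r\cap\{|D^2u_p|>t\omega r^{-2}\}\big|\le \frac{Cr^n}{t^{3/2}},\qquad \big|B_r\cap\{|D|Du_p||>t\omega r^{-2}\}\big|\le \frac{Cr^n}{t^{3}}.$$

In particular, the measure $D^2u_\infty$ of [PZZ] has no singular part.

**Corollary 2.** *In every dimension:*

*(i) As $p\to\infty$, $u_p\to u_\infty$ in $C^{1,\alpha}_{\rm loc}(\Omega)$ for $\alpha<1/3$ and weakly in $W^{2,s}_{\rm loc}(\Omega)$ for $1<s<3/2$. Also $|Du_p|\to|Du_\infty|$ weakly in $W^{1,s}_{\rm loc}(\Omega)$ for $1<s<3$.*

*(ii) At almost every $x\in\Omega$, the function $u_\infty$ is twice differentiable, $\Delta_\infty u_\infty(x)=0$, and*
$$u_\infty(x)=\tfrac12\Big(\max_{\overline B_\varepsilon(x)}u_\infty+\min_{\overline B_\varepsilon(x)}u_\infty\Big)+o(\varepsilon^2).$$

*(iii) Exactly one ascending streamline $\dot\gamma=Du_\infty(\gamma)$ starts at each point of $\Omega$.*

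**Theorem 3 (optimality).** *Let $n\ge2$ and $K=\{0\}$.*

*(a) If $|Du_\infty(x)-Du_\infty(y)|=o(|x-y|^{1/3})$ locally uniformly in $\Omega$, then $\Omega_0$ is a ball centred at $0$.*

*(b) If $\Omega_0=\{(x_1,x'):|x_1|<1,\ |x'|<1\}$, then $u_\infty\notin W^{2,3/2}_{\rm loc}(\Omega)$.*

Thus, when $K$ is a point, the exponent $1/3$ is exact for every $\Omega_0$ except a centred ball. In those rings the smooth functions $u_p$ cannot converge in $C^{1,1/3}_{\rm loc}$. The conclusion of (a) was obtained under the hypothesis $u_\infty\in C^2$ in [SWY] for $n=2$ and in [PZZ] for all $n$.

To our knowledge, parts (a) and (c) of Theorem 1 and the uniformity in (b) are new even for $n=2$. For $n\ge3$, the $C^{1,1/3}$ regularity itself and Corollary 2(ii), (iii) are also new. The proofs use convexity of the level sets, and we make no claim about general $\infty$-harmonic functions.

Section 3 proves semiconcavity by a maximum principle of Bernstein–Pogorelov type. Section 4 shows that semiconcavity and $\Delta_\infty u\ge0$ force the exponent $1/3$. Crasta and Fragalà [CF] earlier used semiconcavity to obtain $C^1$ regularity for $-\Delta_\infty u=1$. Section 5 proves the Hessian bound from a divergence equation for $\Delta u$. As in [KZZ, PZZ], we use that $(\Delta v)^2-|D^2v|^2$ is a divergence.

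## 2. Preliminaries

We use four known facts.

**Fact 1** ([L]; see [PZZ, Lemma 3.1]). For $p<\infty$, $u_p$ is smooth and $Du_p\neq0$ in $\Omega$. Extended by $1$ on $K$, it has convex superlevel sets.

**Fact 2** ([BDM, J]). The comparison principle holds for $\Delta_\infty$, and $u_p\to u_\infty$ uniformly.

**Fact 3** ([CEG]). If $v\in C^1$ satisfies $\Delta_\infty v\ge0$ in the viscosity sense near $\overline B_r(x)$, then $r|Dv(x)|\le\max_{\overline B_r(x)}v-v(x)$.

**Fact 4** ([PZZ, Theorem 1.1, Corollary 1.2, Lemma 8.1]). We have $Du_\infty\ne0$ in $\Omega$. From each point there is an ascending streamline that reaches $K$ in finite time and along which $|Du_\infty|$ is nondecreasing. If $K=\{0\}$, then $|Du_\infty(x)|\to1/\operatorname{dist}(0,\partial\Omega_0)$ as $x\to0$. The last statement rests on [SWY].

For a smooth function $u$ with $Du\ne0$, write
$$m=|Du|,\qquad \nu=Du/m,\qquad X=D^2u,\qquad q=\langle X\nu,\nu\rangle,\qquad f=-\Delta u .$$
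Matrices carry the Frobenius norm, with inner product denoted by a colon. Call $u$ **admissible** if, for some constant $\delta\in(0,1]$,
$$q=\delta f,\qquad\text{and}\qquad \langle X\tau,\tau\rangle\le0\ \text{ for all }\tau\perp\nu. \tag{1}$$
By Fact 1, $u_p$ is admissible for $p<\infty$, with $\delta=1/(p-2)$. The trace of $X$ on $\nu^\perp$ is $-f-q=-(1+\delta)f$. So every admissible function satisfies
$$f\ge0,\qquad q\ge0. \tag{2}$$

In Sections 3–5, all constants $C$, including those implicit in $O(\cdot)$, depend only on $n$.

## 3. Semiconcavity

**Proposition 4.** *There is $A=A(n)>4$ with the following property. If $u$ is admissible near $\overline B_1$ and $m\le1$ on $\overline B_1$, then $D^2u(0)\le AI$.*

*Proof.* The equation is $F(Du,D^2u)=0$, where $F(\xi,X)=\delta\operatorname{tr}X+\langle X\xi,\xi\rangle/|\xi|^2$. Its linearization is
$$\mathcal Lg=a:D^2g+b\cdot Dg,\qquad a=\delta I+\nu\otimes\nu,\qquad b=\frac{2w}{m},\qquad w=X\nu-q\nu .$$
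Write $|\xi|_a^2=\langle a\xi,\xi\rangle$. Since $\mathcal L(\partial_ku)=0$,
$$\mathcal L(m^2/2)=J:=\delta|X|^2+|X\nu|^2. \tag{3}$$

Let $\lambda$ be the largest eigenvalue of $X$. We work on the open set $\{\lambda>0\}$. Since $X\le0$ on a hyperplane, $\lambda$ is simple there, and hence smooth. Put
$$h=\log\lambda,\qquad G=\lambda(\lambda-q)/m^2\ge0 .$$

**Step 1: the top eigenvector is close to $\pm\nu$.** At a given point, choose coordinates in which $X=\operatorname{diag}(\lambda,\lambda_2,\dots,\lambda_n)$, and let $c=\nu_1$. Taking $\tau=e_1-c\nu$ in (1) gives $\lambda-2c^2\lambda+c^2q\le0$. With (2), this yields
$$c^2\ge\tfrac12,\qquad (1-c^2)\lambda\le c^2(\lambda-q).$$
Since $c^2(1-c^2)\le1/4$, it follows that
$$J\ge c^2\lambda^2\ge\frac{\lambda^2}2,\qquad \frac{4(1-c^2)\lambda}{m}\le2\sqrt G. \tag{4}$$

**Step 2: a differential inequality for $h$.** Let $t_k=\sum_ju_{1kj}\nu_j$, where the subscripts on $u$ denote derivatives. At our point, $t_1=\partial_\nu\lambda$ and $\partial_1Du=\lambda e_1$. Since $(\lambda I-X)e_1=0$,
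$$F(Du+se_1,X)=\delta\operatorname{tr}X+\lambda-\frac{m^2(\lambda-q)}{m^2+2smc+s^2}.$$
Hence $F_{\xi_1\xi_1}=-2(4c^2-1)(\lambda-q)/m^2$. Also
$$F_{\xi_1X}:\partial_1X=\frac2m\Big(t_1-c\sum_{k\ge1}\nu_kt_k\Big).$$
Differentiating the equation twice in $x_1$ gives
$$\mathcal Lu_{11}+2\lambda F_{\xi_1X}:\partial_1X+\lambda^2F_{\xi_1\xi_1}=0,$$
that is,
$$\mathcal Lu_{11}=2(4c^2-1)\lambda G-\frac{4(1-c^2)\lambda}{m}\,\partial_\nu\lambda+\frac{4c\lambda}m\sum_{k\ge2}\nu_kt_k .$$

The formula for the second derivatives of a simple eigenvalue, together with $a\ge\nu\otimes\nu$, gives
$$\mathcal L\lambda=\mathcal Lu_{11}+2\sum_{k\ge2}\frac{|Du_{1k}|_a^2}{\lambda-\lambda_k}\ge\mathcal Lu_{11}+2\sum_{k\ge2}\frac{t_k^2}{\lambda-\lambda_k}.$$
Completing squares and using $\sum_{k\ge2}\nu_k^2(\lambda-\lambda_k)=\lambda-q$, we obtain
$$\sum_{k\ge2}\Big(\frac{2t_k^2}{\lambda-\lambda_k}+\frac{4c\lambda}{m}\nu_kt_k\Big)\ge-2c^2\lambda G .$$
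Since $2(3c^2-1)\ge1$, these formulas and (4) give $\mathcal L\lambda/\lambda\ge G-2\sqrt G\,|\partial_\nu h|$. Therefore
$$\mathcal Lh=\frac{\mathcal L\lambda}{\lambda}-|Dh|_a^2\ge\frac G2-3|Dh|_a^2. \tag{5}$$

**Step 3: the drift.** The matrix $\lambda I-X$ is nonnegative, with operator norm at most $2|X|$. The vector $-w$ is the projection of $(\lambda I-X)\nu$ onto $\nu^\perp$. Thus $|w|^2\le2|X|(\lambda-q)$. Moreover $q=\delta f\le\sqrt n\,\delta|X|$. Hence
$$\lambda|w|^2=(\lambda-q)|w|^2+q|w|^2\le(\lambda-q)\big(|X\nu|^2+2\sqrt n\,\delta|X|^2\big),$$
and so
$$|b|^2\le8\sqrt n\,GJ/\lambda^2. \tag{6}$$

**Step 4: the maximum principle.** We may assume $\lambda(0)>0$. Let $\eta=1-|x|^2$. The function $\eta\lambda_+e^{m^2/24}$ attains a positive maximum at an interior point of $B_1$. At that point, $\Phi=h+\log\eta+m^2/24$ satisfies $D\Phi=0$ and $\mathcal L\Phi\le0$.

We have $|D\eta|_a^2\le8$ and $|X\nu|_a^2\le J$. Thus $D\Phi=0$ gives
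$$|Dh|_a^2=\Big|\frac{D\eta}\eta+\frac{mX\nu}{12}\Big|_a^2\le\frac{16}{\eta^2}+\frac J{72}.$$
By (6) and Young's inequality,
$$\mathcal L\log\eta\ge-\frac{2n+10}{\eta^2}-\frac{2|b|}\eta\ge-\frac{2n+10}{\eta^2}-\frac G2-\frac{16\sqrt n\,J}{(\lambda\eta)^2}.$$
Combine these with (3) and (5), and then use $1\le2J/\lambda^2$:
$$0\ge\mathcal L\Phi\ge\frac J{24}-\frac{2n+58}{\eta^2}-\frac{16\sqrt n\,J}{(\lambda\eta)^2}\ge J\Big(\frac1{24}-\frac{4n+116+16\sqrt n}{(\lambda\eta)^2}\Big).$$
So $\lambda\eta\le C$ at the maximum point, and $\lambda(0)\le e^{1/24}C$. ∎

In the next two sections we assume that
$$u\text{ is admissible in }B_2,\qquad m\le1,\qquad X\le AI. \tag{7}$$
Put $v=A|x|^2-u$ and $M=D^2v=2AI-X$. By (2) and (7),
$$M\ge AI,\qquad\langle M\nu,\nu\rangle\le2A. \tag{8}$$

## 4. The Hölder estimate

**Proposition 5.** *Under (7), $|Du(x)-Du(y)|\le10\,(A|x-y|)^{1/3}$ for all $x,y\in B_1$.*

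*Proof.* Let $\sigma=A|x-y|$. Since $m\le1$, we may assume $0<\sigma\le1$. By (8), $Dv$ is a diffeomorphism of $B_2$ onto its image. Write $Dv(y)-Dv(x)=de$ with $|e|=1$. Then $0<d\le2\sigma+2\le4<A$.

If $|\xi-Dv(x)|<A$, then $z\mapsto v(z)-\xi\cdot z$ has positive outward derivative on $\partial B_1(x)$. It therefore has an interior minimum in $B_1(x)$, so $\xi\in Dv(B_2)$. Consequently there is a smooth curve $z:[0,d]\to B_2$ from $x$ to $y$ with
$$Dv(z(s))=Dv(x)+se,\qquad z'=M^{-1}e .$$

Define $k(s)=e\cdot Du(z(s))$ and $\rho(s)=2A\,e\cdot(z(s)-x)$. Since $Du(z)=2Az-Dv(z)$,
$$k(s)-\rho(s)=k(0)-s .$$
By Cauchy–Schwarz and (8),
$$k^2\le\langle M\,Du,Du\rangle\,\langle M^{-1}e,e\rangle\le2A\,e\cdot z'=\rho' .$$
Hence $0\le\rho\le\rho(d)\le2\sigma$ and $\int_0^dk^2\le2\sigma$. It follows that
$$\frac{d^3}{12}\le\int_0^d(k(0)-s)^2\,ds\le2\int_0^d(k^2+\rho^2)\,ds\le4\sigma+32\sigma^2\le36\sigma .$$
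So $d\le8\sigma^{1/3}$, and $|Du(x)-Du(y)|\le d+2\sigma\le10\sigma^{1/3}$. ∎

## 5. The Hessian estimate

**Proposition 6.** *Assume (7) and put $\Lambda=1+f$. Then $|X|\le C\Lambda$ and $|Dm|^2\le C\Lambda$. Moreover, for every $N>1$,*
$$\int_{B_1\cap\{\Lambda\ge N\}}\Lambda\,dx\le CN^{-1/2}. \tag{9}$$

*Proof.* **Step 1: elementary bounds.** Let $\lambda_i$ be the eigenvalues of $X$. The eigenvalues $\mu_i=2A-\lambda_i$ of $M$ satisfy $\mu_i\ge\max(A,|\lambda_i|)$, and $\operatorname{tr}M=2nA+f$. By (8), $|M\nu|^2\le2A\operatorname{tr}M$. Since $Dm=X\nu$, we obtain
$$|X|\le C\Lambda,\qquad|Dm|^2=|X\nu|^2\le C\Lambda,\qquad\delta\Lambda=\delta+q\le C. \tag{10}$$

Define
$$P=(\Delta v)^2-|D^2v|^2=\sum_{i\ne j}\mu_i\mu_j,\qquad T=X+fI,\qquad S=f^2-|X|^2=-T:X .$$
Then $\operatorname{div}T=0$ and $\partial_kS=-2T:\partial_kX$. The eigenvalues of $TX$ are $-\lambda_i\sum_{j\ne i}\lambda_j$. Hence
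$$\Lambda\le P\le C\Lambda^2,\qquad|S|\le P,\qquad|TX|\le P. \tag{11}$$
For $\chi\in C_c^\infty(B_2)$, integration by parts gives
$$\int\chi P=\int\big(\langle D^2\chi\,Dv,Dv\rangle-|Dv|^2\Delta\chi\big).$$
Since $P\ge0$ and $|Dv|\le C$,
$$\int_{B_{3/2}}P\le C. \tag{12}$$

**Step 2: an equation for $\Lambda$.** Let $\ell=\log m$ and $Y=Du/m^2$. Direct differentiation gives
$$D\ell=XY,\qquad m^2D^2\ell=X^2+\sum_k(\partial_ku)\,\partial_kX-2X\nu\otimes X\nu, \tag{13}$$
$$m^2\operatorname{div}Y=-f-2q=O(\Lambda),\qquad m^2\operatorname{div}(TY)=-S-2\langle TX\nu,\nu\rangle=O(P). \tag{14}$$
The equation in (1) reads $\delta f=Du\cdot D\ell$. Taking its Laplacian,
$$\begin{aligned}\delta\Delta f&=-Df\cdot D\ell+2X:D^2\ell+Du\cdot D\Delta\ell\\&=\operatorname{div}(\Delta\ell\,Du)-\operatorname{div}(fD\ell)+2T:D^2\ell .\end{aligned}$$
We treat the three terms using (10), (11), (13), (14) and $D\ell=TY-fY$:
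$$\begin{aligned}
\Delta\ell\,Du&=\big(f^2-S-Du\cdot Df-2|X\nu|^2\big)Y,\\
-\operatorname{div}(fD\ell)&=\operatorname{div}(f^2Y)-TY\cdot Df+m^{-2}O(\Lambda P),\\
2T:D^2\ell&=-Y\cdot DS+m^{-2}\big(2\operatorname{tr}(TX^2)-4\langle TX\nu,X\nu\rangle\big)\\
&=-\operatorname{div}(SY)+m^{-2}O(\Lambda P).
\end{aligned}$$
Put
$$H=Du\cdot D\Lambda-2\Lambda^2,\qquad R=2(\Lambda^2-f^2)+2S+2|X\nu|^2 .$$
We have shown that
$$\operatorname{div}\big(\delta D\Lambda+(H+R)Y\big)+TY\cdot D\Lambda=\frac E{m^2},\qquad|R|\le CP,\quad|E|\le C\Lambda P. \tag{15}$$

**Step 3: testing the equation.** For $s\ge1$ let
$$\theta(s)=s^{-5/2}\mathbf 1_{\{s<N\}},\qquad\psi(s)=\int_s^\infty\theta,\qquad\Psi(s)=\int_s^\infty\psi,\qquad\Theta(s)=2\min(s,N)^{1/2}.$$
From now on these functions are evaluated at $\Lambda$. They satisfy
$$0\le\psi\le\Lambda\theta,\qquad\Lambda^2\theta\le1,\qquad0\le\Psi\le2. \tag{16}$$

Fix $\eta\in C_c^\infty(B_{3/2})$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$, and let $\zeta=m\eta$. Multiply (15) by the Lipschitz function $\psi\zeta^2$ and integrate by parts. Since $\zeta^2Y\cdot D\Lambda=\eta^2(H+2\Lambda^2)$, we get
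$$\begin{aligned}
&\int\theta\big[\delta\zeta^2|D\Lambda|^2+\eta^2(H+R)(H+2\Lambda^2)\big]\\
&\quad=\int\psi\big[2\delta\zeta\,D\zeta\cdot D\Lambda+(H+R)\,Y\cdot D(\zeta^2)+\eta^2E\big]-\int\Psi\operatorname{div}(\eta^2T\,Du).
\end{aligned} \tag{17}$$
By (10) and (11),
$$\begin{aligned}
\delta|D\zeta|^2&\le C\delta\Lambda\le C,\\
Y\cdot D(\zeta^2)&=2\eta(\eta q+Du\cdot D\eta)=O(\eta),\\
\operatorname{div}(\eta^2T\,Du)&=-\eta^2S+2\eta\langle T\,Du,D\eta\rangle=O(P).
\end{aligned}$$
With (16) and Young's inequality, these give
$$2\delta\psi\zeta|D\zeta||D\Lambda|\le\delta\theta\zeta^2|D\Lambda|^2+C,\qquad \psi\,|H\,Y\cdot D(\zeta^2)|\le\tfrac12\theta\eta^2H^2+C .$$
All the other integrands on the right of (17) are $O(P)$.

On the left of (17), the bound $R^2\le CP^2\le C\Lambda^2P$ gives
$$(H+R)(H+2\Lambda^2)\ge\tfrac12H^2+2\Lambda^2H-C\Lambda^2P .$$
The terms in $|D\Lambda|^2$ and $H^2$ now cancel. By (12) and (16),
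$$\int\eta^2\theta\Lambda^2H\le C. \tag{18}$$

**Step 4: cancellation at the critical exponent.** Since $\Theta'(s)=s^2\theta(s)$,
$$\theta\Lambda^2H=Du\cdot D[\Theta(\Lambda)]-2\theta\Lambda^4\quad\text{a.e.}$$
Integrate by parts in (18), using $-\Delta u=\Lambda-1$. As $\Theta\le2P$, (12) gives
$$\int\eta^2\big(\Lambda\Theta-2\theta\Lambda^4\big)\le C+\int\Theta\,\big(\eta^2+Du\cdot D(\eta^2)\big)\le C .$$
The function $\Lambda\Theta-2\theta\Lambda^4$ vanishes on $\{\Lambda<N\}$ and equals $2N^{1/2}\Lambda$ on $\{\Lambda\ge N\}$. This proves (9). ∎

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* By translation and scaling, assume that the ball is $B_4=B_4(0)$. Write $\omega_p=\operatorname{osc}_{B_4}u_p$.

Let $p<\infty$. The function $u=u_p/\omega_p$ is admissible, and $\Delta_\infty u\ge0$ by (2). Fact 3 gives $m\le1$ in $B_3$. Proposition 4, applied around each point of $B_2$, gives (7) and hence (a). Proposition 5 gives (b). By (9),
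$$|B_1\cap\{\Lambda\ge N\}|\le CN^{-3/2}$$
for $N>1$, and this is trivial for $0<N\le1$. Together with (10), it gives (c).

Now let $p\to\infty$. By Fact 2, $u_p\to u_\infty$ uniformly and $\omega_p\to\omega_\infty$, so (a) passes to the limit. By (b) and Arzelà–Ascoli, $Du_p\to Du_\infty$ uniformly in $B_1$, and (b) passes to the limit.

Up to the value of $C$, the bounds in (c) are equivalent to
$$\int_Z|D^2u_p|\le C\omega_p|Z|^{1/3},\qquad\int_Z\big|D|Du_p|\big|\le C\omega_p|Z|^{2/3}$$
for all measurable $Z\subset B_1$. By (c), $D^2u_p$ and $D|Du_p|$ are bounded in $L^{5/4}(B_1)$. So they converge weakly in that space to $D^2u_\infty$ and $D|Du_\infty|$. Weak lower semicontinuity gives the same integral bounds for $p=\infty$. ∎

*Proof of Corollary 2.* Write $u=u_\infty$. Part (i) follows from Theorem 1, Fact 2 and compactness.

For (ii), Theorem 1(a) and Alexandrov's theorem give a second-order Taylor expansion at almost every $x$. The Taylor polynomial plus or minus $\varepsilon|y-x|^2$ is a test function at $x$, so $\Delta_\infty u(x)=0$. Since $Du(x)\ne0$, the maximum and minimum of $u$ on $\overline B_\varepsilon(x)$ are attained at points $x\pm\varepsilon\nu(x)+o(\varepsilon)$. By the expansion, their values are $u(x)\pm\varepsilon|Du(x)|+o(\varepsilon^2)$.

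For (iii), existence is part of Fact 4. By Theorem 1(a), locally $\langle Du(x)-Du(y),x-y\rangle\le C'|x-y|^2$ for some constant $C'$. Two nearby streamlines therefore satisfy $\frac d{dt}|\gamma_1-\gamma_2|^2\le2C'|\gamma_1-\gamma_2|^2$. Gronwall's inequality gives forward uniqueness. ∎

## 7. Proof of Theorem 3

Write $u=u_\infty$ and $\nu=Du/|Du|$.

### Part (a)

All error terms below are uniform for $x$ in compact subsets of $\Omega$, and constants may depend on the subset. Since $Du\ne0$, the field $\nu$ also has modulus of continuity $o(|x-y|^{1/3})$.

For small $r>0$, let $y=x+r\nu(x)$, and let $z$ minimize $u$ on $\overline B_r(y)$. Since $Du\neq0$, the point $z$ lies on the sphere and $y=z+r\nu(z)$. Hence $x-z=r(\nu(z)-\nu(x))$. This implies
$$|x-z|=o(r^{3/2}),\qquad\nu(z)\cdot(x-z)=\frac{|x-z|^2}{2r}.$$
Expanding $u$ at $z$, we obtain
$$u(x)-u(z)\le C\frac{|x-z|^2}{r}+C|x-z|^{4/3}=o(r^2).$$

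Put $g(r)=u(x+r\nu(x))-u(x)$. Fact 3, applied to $-u$, gives
$$rg'(r)\le r|Du(y)|\le u(y)-u(z)\le g(r)+o(r^2). \tag{19}$$
Thus $(g(r)/r)'\le o(1)$, and so $g(r)/r\le|Du(x)|+o(r)$. Substituting in (19),
$$|Du(x+r\nu(x))|\le|Du(x)|+o(r). \tag{20}$$

Iterate (20) along the Euler polygon of $\nu$ that starts at $x$, with step $r$ and a fixed small length. The accumulated error tends to zero with $r$. A subsequence of these polygons converges to an integral curve of $\nu$. By Corollary 2(iii), this curve is an initial arc of the streamline from $x$. Since $x$ is arbitrary, $|Du|$ is nonincreasing along every streamline.

Let $d=\operatorname{dist}(0,\partial\Omega_0)$. Fact 4 now gives $|Du|\ge1/d$ throughout $\Omega$. Integrating along the streamline from $x$ to $0$,
$$1>1-u(x)=\int|Du|\,ds\ge|x|/d .$$
Hence $\Omega_0=B_d(0)$.

### Part (b) for $n=2$

Let $U$ be the potential of the punctured square. After a similarity, the square has vertices $(0,0)$, $(1,\pm1)$, $(2,0)$ and centre $(1,0)$, in coordinates $(t,y)$. We show that $U$ is not locally $W^{2,3/2}$ near the half-diagonal $\Gamma=(0,1)\times\{0\}$.

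Let $g(t)=U(t,0)$, so that $g(0)=0$ and $g(1)=1$. By symmetry, $U_y=0$ on $\Gamma$. Since $DU\ne0$, we have $g'>0$ on $(0,1)$, and $\Gamma$ is a streamline. By Fact 4 and Corollary 2(iii), $g$ is convex on $(0,1)$. By Theorem 1(a), $g'$ is then locally Lipschitz.

Comparison with Aronsson's solution $t^{4/3}-|y|^{4/3}$ gives $g(t)\le t^{4/3}$, so $g$ is not affine. Therefore $g''$ exists and is positive on a set of positive measure.

Suppose that $U$ is locally $W^{2,3/2}$ near $\Gamma$. By Fubini's theorem and Hölder's inequality, $U_y(t,y)=o(|y|^{1/3})$ as $y\to0$, for almost every $t\in(0,1)$. For these $t$,
$$V(t,y):=U(t,y)-g(t)=o(|y|^{4/3}).$$
By Egorov's theorem, this holds uniformly for $t$ in a set $Z\subset\{g''>0\}$ of positive measure. Let $t_0\in Z$ be a density point of $Z$, and put $\kappa=g''(t_0)>0$.

Consider the rectangle $Q_r=\{|t-t_0|\le r,\ |y|\le r^{3/2}\}$. Each $t\in[t_0-r,t_0+r]$ lies between two points of $Z$ at distance $o(r)$ from it, uniformly in $t$. Near $(t_0,0)$, the function $V$ is semiconcave in $t$, uniformly in $y$, by Theorem 1(a) and the convexity of $g$. Hence $V\ge-o(r^2)$ on $Q_r$.

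Define
$$\varphi(t,y)=g(t_0)+g'(t_0)(t-t_0)+\frac\kappa4(t-t_0)^2-\frac{y^2}r .$$
Then $U-\varphi$ vanishes at $(t_0,0)$, and on $Q_r$,
$$U-\varphi\ge\frac\kappa4(t-t_0)^2+\frac{y^2}r-o(r^2).$$
So its minimum over $Q_r$ is attained at a point with $t-t_0=o(r)$ and $y=o(r^{3/2})$. For small $r$ this point is interior, and the supersolution property gives $\Delta_\infty\varphi\le0$ there. But at that point
$$\Delta_\infty\varphi=\frac\kappa2\varphi_t^2-\frac{8y^2}{r^3}\longrightarrow\frac\kappa2g'(t_0)^2>0\qquad(r\to0),$$
a contradiction.

### Part (b) for $n\ge3$

Regard $U$ again as the potential of $(-1,1)^2\setminus\{0\}$, and set $\tilde u(x)=U(x_1,|x'|)$. Since $U$ is even in its second variable, $\tilde u\in C^1(\Omega)$.

Each $x\in\Omega$ lies in a two-dimensional plane containing the $x_1$-axis. The vector $D\tilde u(x)$ is tangent to this plane, and the restriction of $\tilde u$ to the plane is a copy of $U$. A test function touching $\tilde u$ at $x$ has gradient $D\tilde u(x)$ there. Its $\infty$-Laplacian at $x$ therefore equals that of its restriction to the plane.

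Thus $\tilde u$ is $\infty$-harmonic, and $\tilde u=u$ by Fact 2. The open half-diagonals of the square avoid the axis. So $u\in W^{2,3/2}_{\rm loc}(\Omega)$ would imply that $U$ is locally $W^{2,3/2}$ near them, contrary to the planar case. ∎
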